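\documentclass[a4paper, reqno, 12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\a{\alpha}
\def\b{\beta}
\def\l{\lambda}
\def\k{\kappa}
\def\s{\sigma}
\def\t{\tau}
\def\G{\Gamma}
\def\L{\Lambda}
\def\i{^{-1}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\bG}{\mathbf G}
\newcommand{\bA}{\mathbf A}
\newcommand{\bL}{\mathbf L}
\newcommand{\BN}{\mathbb N}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\vo}{\mathsf o}
\newcommand{\vp}{\mathsf p}
\newcommand{\ed}{\mathsf e}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Powers of compact open sets]{Powers of compact open sets in $p$-adic groups and their Newton points}
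\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reductive $p$-adic groups, Newton points, Demazure product, rational growth}
\subjclass[2020]{20G25, 22E35, 20F69}

\begin{abstract}
We show that the powers $S^n$ of any compact open subset $S$ of a reductive group over a non-archimedean local field, and the Newton points occurring in them, are described for all $n$ by finitely many linear inequalities and congruences. In particular, such a group has rational growth series for every compact open generating set.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\bG$ be a connected reductive group over a non-archimedean local field $F$ of any characteristic, and put $G=\bG(F)$. Let $\L$ be the cocharacter lattice of a maximal split torus, embedded in $G$ by $\l\mapsto t^\l$, and let $K_0$ be a special maximal compact subgroup. An element $g\in G$ has a Hodge point $\k(g)$, which records $K_0gK_0$, and a Newton point $\nu(g)=\lim \k(g^n)/n$. For a compact open subset $S\subset G$ we study the powers
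$$S^n=\{s_1\cdots s_n;\ s_i\in S\},\qquad n\ge 1.$$
These are the supports of the powers of a nonnegative Hecke operator of arbitrary level. If $S$ contains $1$ and generates $G$, they are the balls of a word metric.

When $S$ is an Iwahori double coset $IwI$, the largest cell of $S^n$ is indexed by the Demazure power $w^{\ast,n}$. He \cite{He21} discovered that the growth of this cell is governed by a Newton point. For split $\bG$, his theorem says that $\lim \ell(w^{\ast,n})/n=\<2\rho,\nu_{b_w}\>$, where $[b_w]$ is the generic $\s$-conjugacy class of $w$. This computes the dimension of the affine Deligne-Lusztig variety $X_w(b_w)$. Explicit formulas for Demazure products and generic Newton points followed in \cite{HN21}, \cite{Sc1} and \cite{Sc2}. These results concern the largest cell, and they depend on Coxeter combinatorics which is not available below Iwahori level.

We describe the whole of $S^n$, and all of its Newton points, at every level. A subset of a lattice is called \emph{semilinear} if it is a finite Boolean combination of sets given by integral linear inequalities and congruences. Let $q$ be the cardinality of the residue field.

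\begin{theorem}\label{main}
Let $S\subset G$ be nonempty, compact and open. Let $K\subset K_0$ be an open subgroup with $KSK=S$.

(1) For all $a,b\in G$, the set $\{(\l,n);\ at^\l b\in S^n\}$ is semilinear.

(2) The set $\{(\nu(g),n);\ g\in S^n\}$ is semilinear.

(3) The series $\sum_n \vol(S^n)T^n$ is a rational function of $T$. The number of $K$-double cosets in $S^n$ is a quasi-polynomial in $n$ for large $n$.

(4) There is a rational polytope $\Delta$ such that $\nu(S^n)\subset n\Delta$, and such that $\k(S^n)$ and $\nu(S^n)$ are at bounded Hausdorff distance from $n\Delta$. Let $c$ be the maximum of $2\rho$ on $\Delta$ and $d$ the dimension of the face where it is attained. Then
$$\vol(S^n)\asymp n^dq^{cn},\qquad c=\max\Big\{\frac{\<2\rho,\nu(g)\>}{m};\ g\in S^m,\ 1\le m\le [K_0:K]\Big\}.$$
\end{theorem}

Finitely many pairs $(a,b)$ suffice to reach all $K$-double cosets, so (1) is a finite and exact description of all the powers at once. Part (4) is the analogue of He's formula at arbitrary level. The comparison with affine Deligne-Lusztig varieties is made in \S\ref{sec:adlv}. Apart from that subsection we work with $F$-points, and we do not treat $\s$-conjugation at deeper level.

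Theorem \ref{main} comes from a structure theorem. Call a subset of $G$ \emph{semilinear} if it is a finite union of sets $Ct^XD$, with $C,D\subset G$ compact open and $X\subset\L$ semilinear.

\begin{theorem}\label{kleene}
The class of semilinear subsets of $G$ is closed under Boolean operations and products. The subsemigroup generated by a semilinear subset is semilinear. In particular, every compactly generated open subsemigroup of $G$ is semilinear.
\end{theorem}

For split tori these statements are classical facts about sumsets in lattices, see \cite{GS}, \cite{ES} and \cite{Kh}. Rational growth for all generating sets is known for virtually abelian groups \cite{Bs} and for hyperbolic groups \cite{Ca}. For reductive groups of higher rank, the closest results we know are approximate. Abels and Margulis \cite{AM} describe word metrics up to a bounded error. Breuillard and Sert \cite{BS} show that $\k(S^n)/n$ converges to a convex set, the joint spectrum; they work over $\BR$, where every convex body in the Weyl chamber occurs, and note that convergence and convexity persist over $F$. Breuillard \cite{Br} shows that an ultrametric joint spectral radius is attained by a product of bounded length, which is essentially the attainment assertion in (4). The exact description of $S^n$ and of its Newton points, the rationality of growth, and the polyhedrality of $\Delta$ appear to be new. Some finiteness hypothesis is needed in Theorem \ref{kleene}, since open subsemigroups can have non-polyhedral limit cones \cite[\S5.3]{Be}.

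Let us outline the proof. For fixed $n$, membership in $S^n$ is a first-order condition, but there is no evident bound on its complexity as $n$ grows. We obtain one by induction on $\dim\bG$, after generalizing from powers of $S$ to products along paths in a finite graph. If all partial products along a path stay near a coset of a smaller reductive group $L$, then the path can be rewritten as a path in a larger graph with labels in $L$, and induction applies.

We prove a dichotomy for open subsemigroups $\G$. Either all paths are confined in this way, or $\G$ contains all unipotent radicals modulo the center. In the second case, the action on the finite set of $K$-orbits in the flag variety produces a rational polyhedral cone. Elements with Hodge point deep inside the cone are written down explicitly. Paths ending near a face of the cone are almost geodesic, and this again confines them to a smaller group.

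The separation of interior and boundary follows Khovanskii \cite{Kh}. The dichotomy is modeled on the theorem of Tits and Prasad on open subgroups \cite{Pr}, and on the work of San Martin and Tonelli \cite{ST} on semigroups in real groups; see \cite{FM} for local fields. Other borrowed ideas are credited where they occur.

\section{Preliminary}

\subsection{Notations}\label{sec:notation}
Fix a uniformizer $\varpi$ and a maximal split torus $\bA$. Let $Z$ and $N$ be the groups of $F$-points of its centralizer and normalizer, and $W=N/Z$. We write $\dot w$ for a representative of $w\in W$. Put $\L=X_*(\bA)$, $V=\L\otimes\BR$ and $t^\l=\l(\varpi\i)$.

Fix simple roots $\Pi$, with opposite minimal parabolic subgroups $P=ZU$ and $P^-=ZU^-$. For $J\subset\Pi$ we have $P_J=M_JU_J$ and $P_J^-=M_JU_J^-$. The big cell $\CO_J=U_J^-M_JU_J$ is open and dense in $G$, and is homeomorphic to the product of its three factors. The subgroup $G^+$ generated by $U$ and $U^-$ is normal, contains representatives of all elements of $W$, and satisfies $G=G^+Z$. In particular $t^\l$ is central modulo $G^+$.

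Let $V^+$ and $\L^+$ be the sets of dominant elements, $v^+$ the dominant $W$-conjugate of $v\in V$, and $\le$ the dominance order. A vector is \emph{central} if all roots vanish on it. A linear form on $V$ is \emph{dominant} if it is nonnegative on the simple coroots. An example is $2\rho$, the sum of the positive roots with multiplicities.

Define $H:Z\to V$ by $|\chi(z)|=q^{\<\chi,H(z)\>}$ for all rational characters $\chi$. Then $H(t^\l)=\l$, the kernel of $H$ is compact, and its image is a lattice. Extend $H$ to $P$ and $P^-$, trivially on $U$ and $U^-$. Put $Z^+=H\i(V^+)$. We take $K_0$ to fix a special point in the apartment of $\bA$, and normalize $\vol(K_0)=1$. By \cite[\S4.4]{BT}, we have $G=K_0P=P^-K_0=K_0Z^+K_0$, the formula $\k(kzk')=H(z)$ for $z\in Z^+$ defines a proper map $\k:G\to V^+$, and
\begin{equation}\label{eq:BT}
\k(gh)\le\k(g)+\k(h),\qquad H(p)\le\k(p)\quad\text{for } p\in P\cup P^-.
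\end{equation}

A varying element is called \emph{bounded} if it stays in a compact set depending only on the fixed data. By \eqref{eq:BT}, multiplication by bounded elements changes $\k$ by a bounded amount. By Gordan's lemma, $H(Z^+)$ is a finite union of translates of $\L^+$. So for any open subgroup $K\subset K_0$ there are finitely many $k_i,k_i'\in K_0$ and $z_i\in Z^+$ with
\begin{equation}\label{eq:cartan}
G=\bigcup_i Kk_i\,t^{\L^+}z_i\,k_i'K.
\end{equation}
In particular, every $g$ equals $at^\l b$ with $\l\in\L^+$ and $a,b$ bounded. We will use the following consequence.

(a) Let $\bL\subset\bG$ be a connected normal subgroup. If $\k(g)$ is at bounded distance from the span of the $\l\in\L$ that factor through $\bL$, then $g$ is the product of an element of $\bL(F)$ and a bounded element.

Indeed, $g=at^\l b=(at^\l a\i)ab$ with such a $\l$ and with $a,b$ bounded.

If $u\in U$ and $v\in U^-$ are bounded and $z\in Z^+$, then $z\i uz$ and $zvz\i$ are bounded. A sequence $\l_n\in\L^+$ has \emph{type $J$} if $\<\a,\l_n\>$ is constant for $\a\in J$ and tends to infinity for $\a\in\Pi\setminus J$. Every sequence in $\L^+$ has a subsequence of some type. For a sequence of type $J$, conjugation by $t^{\l_n}$ on $M_J$ does not depend on $n$. Moreover $t^{-\l_n}ut^{\l_n}\to1$ and $t^{\l_n}vt^{-\l_n}\to1$, uniformly for bounded $u\in U_J$ and $v\in U_J^-$.

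An open normal subgroup $K$ of $K_0$ is \emph{good} if $K=(K\cap U^-)(K\cap Z)(K\cap U)$, and if $z\i(K\cap U)z$ and $z(K\cap U^-)z\i$ lie in $K$ for all $z\in Z^+$. Good subgroups form a basis of neighborhoods of $1$, see \cite[\S I.2]{SS}. For $K$ good, $\l,\mu\in\L^+$ and $z\in Z^+$, the factorization gives
\begin{equation}\label{eq:good}
Kt^\l Kt^\mu K=Kt^{\l+\mu}K,\qquad \vol(Kt^\l zK)=q^{\<2\rho,\l\>}\vol(KzK).
\end{equation}

\subsection{Semilinear subsets of lattices}\label{sec:lattice}
Let $\BN=\{0,1,2,\dots\}$. We use the following results of \cite{GS}, \cite{ES} and \cite{Kh}.

(a) Semilinear sets are stable under Boolean operations, direct products, and images and preimages by affine maps of lattices.

(b) A set is semilinear if and only if it is a finite union of translates of finitely generated submonoids. It is then a finite disjoint union of sets $x_0+\sum_{j\ge1}\BN x_j$, each with linearly independent $x_1,x_2,\dots$.

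(c) A finitely generated submonoid $X$ of a lattice contains an element $x_0$ such that $x_0+(\BR_{\ge0}X\cap\BZ X)\subset X$.

\subsection{Newton points}
The first lemma is well known. The second is a form of the perturbation arguments of \cite{AMS} and \cite{Be}. In both, $K$ is any compact open subgroup.

\begin{lemma}\label{lem:power}
For $g\in G$ there are $e\ge1$, $\l\in\L^+$, a conjugate $\t$ of $t^\l$, and $k\in K$ commuting with $\t$, such that $g^e=\t k$. Consequently $\nu(g)=\lim\k(g^n)/n$ exists and equals $\l/e$.
\end{lemma}

\begin{proof}
Call an element compact if it lies in a compact subgroup. Such an element has a power in $K$. Some power of $g$ has the form $su$, where $s$ lies in an $F$-torus and $u$ is a compact element centralizing that torus. In characteristic zero this is the Jordan decomposition, and in positive characteristic a power of $g$ is semisimple. A power of $s$ is the product of $\mu(\varpi\i)$ and a compact element of the torus, for an $F$-cocharacter $\mu$ of the torus. Finally, $\mu$ is conjugate to an element of $\L^+$.
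\end{proof}

\begin{lemma}\label{lem:perturb}
(1) For all $g,g'\in G$ there is $k\in K$ such that $\k(gkg')-\k(g)-\k(g')$ is bounded, independently of $g$ and $g'$.

(2) Let $g_n$ be a sequence in $G$. After passing to a subsequence, there are $J\subset\Pi$, $h\in G$, $m\in M_J$ and a sequence $\l_n$ of type $J$, killed by $J$, such that $ht^{\l_n}mh\i\in Kg_nK$. Both $\k(g_n)-\l_n$ and $\nu(t^{\l_n}m)-\l_n$ are bounded.
\end{lemma}

\begin{proof}
We may assume that $K$ is normal in $K_0$.

(1) Write $g=k_1zk_2$ and $g'=k_3z'k_4$ with $k_i\in K_0$ and $z,z'\in Z^+$. Each of the finitely many cosets of $K$ in $K_0$ meets $U^-ZU$. So we can arrange that $k_2kk_3=vz''u$ with bounded $v\in U^-$, $z''\in Z$ and $u\in U$. Then $zvz''uz'=(zvz\i)\,zz''z'\,(z'{}\i uz')$, and the outer factors are bounded.

(2) By \eqref{eq:cartan} we may assume that $g_n\in Kat^{\l_n}bK$, with $a,b$ fixed and $\l_n$ of some type $J$. Replacing $\l_n$ by $\l_n-\l_1$ and $b$ by $t^{\l_1}b$, we may assume that $J$ kills $\l_n$. Choose $k\in K$ with $bka=vmu\in\CO_J$, and put $h=au\i$. Then
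$$h\i(at^{\l_n}bk)h=ut^{\l_n}vm=(ut^{\l_n}vt^{-\l_n}u\i)\cdot t^{\l_n}m\cdot(m\i t^{-\l_n}ut^{\l_n}m).$$
The outer factors tend to $1$, which proves the first assertion. The second follows from \eqref{eq:BT}, because $(t^{\l_n}m)^j=t^{j\l_n}m^j$.
\end{proof}

\subsection{Demazure powers and affine Deligne-Lusztig varieties}\label{sec:adlv}
This subsection is not used later. Let $\bG$ be split, $I$ an Iwahori subgroup and $S=IwI$. Then $S^n$ contains $Iw^{\ast,n}I$, and it lies in the union of the cells $IxI$ with $x\le w^{\ast,n}$. The number of these cells grows polynomially. So the constant $c$ of Theorem \ref{main} is $\lim\ell(w^{\ast,n})/n$, and \cite[Theorem 0.1]{He21} reads $\dim X_w(b_w)=\ell(w)-c$.

Let $\breve I$ be the Iwahori subgroup over the completed maximal unramified extension. For $g\in G$, our $\nu(g)$ is the Newton point of the $\s$-conjugacy class of $g$, up to the involution $v\mapsto(-v)^+$ caused by our choice of $t^\l$. With this identification, $\nu(IxI)$ is the set of Newton points of the $\s$-conjugacy classes meeting $\breve Ix\breve I$. To see this, let $s$ be a simple reflection. Both sets are the same for $x$ and $sxs$ if $\ell(sxs)=\ell(x)$, and both are the union of the sets for $sx$ and $sxs$ if $\ell(sxs)<\ell(x)$. By \cite[Theorem A]{HN14} these moves reduce us to elements $x$ of minimal length in their conjugacy class. For those, $\breve Ix\breve I$ lies in one $\s$-conjugacy class by \cite[Theorem 3.5]{He14}.

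Hence for $S=IwI$, Theorem \ref{main}(2) describes the pairs $([b],n)$ such that $[b]$ meets $(\breve Iw\breve I)^n$. These are the pairs for which the affine Deligne-Lusztig variety attached to $b$ and the $n$-tuple $(w,\dots,w)$ is nonempty.

\section{Semilinear subsets of $G$}

A semilinear subset of $G$ is bi-invariant under some compact open subgroup. The notion does not depend on $\bA$, since maximal split tori are conjugate. In the definition we may take each $X$ to be a finitely generated submonoid of $\L^+$: cut $X$ along the Weyl chambers, use \S\ref{sec:lattice}(b), and absorb translations and elements of $N$ into $C$ and $D$.

\subsection{Boolean operations}

\begin{proposition}\label{prop:bool}
A subset $Y\subset G$ is semilinear if and only if it is bi-invariant under a compact open subgroup and $\{\l\in\L;\ at^\l b\in Y\}$ is semilinear for all $a,b\in G$. In particular, semilinear subsets form a Boolean algebra.
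\end{proposition}

\begin{proof}
The conditions are sufficient by \eqref{eq:cartan}. For necessity we first prove the following.

(a) For compact open $C,D$, the set $E(C,D)=\{\mu\in\L^+;\ t^{-\mu}Ct^\mu\cap D\ne\emptyset\}$ is semilinear.

It suffices to show that for some $n$, membership in $E(C,D)$ depends only on the numbers $\min(\<\a,\mu\>,n)$ for $\a\in\Pi$. If not, there are sequences $\mu_n\in E(C,D)$ and $\mu_n'\notin E(C,D)$ of the same type $J$, with the same values on $J$. Choose $c_n\in C$ with $d_n=t^{-\mu_n}c_nt^{\mu_n}\in D$. We may assume that $c_n\to c$ and $d_n\to d$.

On $G/P_J$, the maps $t^{\mu_n}$ contract compact subsets of the open cell $\CO_J/P_J$ to the base point. Choose $x$ such that $x$ and $dx$ both lie in the open cell. Taking limits in $c_nt^{\mu_n}x=t^{\mu_n}d_nx$ gives $c\in P_J$. Symmetrically, $d\in P_J^-$.

Thus for large $n$ we can write $c_n=v_nm_nu_n$ and $d_n=v_n'm_n'u_n'$ in $\CO_J$. All six factors converge, $v_n\to1$ and $u_n'\to1$. Put $c_n'=(t^{\mu_n'}v_n't^{-\mu_n'})m_nu_n$. Then $c_n'\to c$, and
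$$t^{-\mu_n'}c_n't^{\mu_n'}=v_n'm_n'(t^{-\mu_n'}u_nt^{\mu_n'})\to d.$$
Since $C$ and $D$ are open, $\mu_n'\in E(C,D)$ for large $n$. This contradiction proves (a).

After cutting along Weyl chambers and changing $C$ and $D$, it remains to treat the set $\{\l\in\L^+;\ t^\l\in Ct^XD\}$ for semilinear $X\subset\L^+$. If $t^\l\in Ct^\mu D$ with $\l,\mu\in\L^+$, then $\delta=\l-\mu$ lies in a fixed finite set. For each $\delta$, the condition $t^{\mu+\delta}\in Ct^\mu D$ means that $\mu\in E(t^{-\delta}C,D\i)$. So (a) applies.
\end{proof}

\subsection{Products}
The next proof uses the fact that a geodesic in the building, seen from a fixed point, folds only a bounded number of times (cf.~\cite{KM}). We need a version that keeps track of $K$-double cosets.

\begin{proposition}\label{prop:prod}
The product of two semilinear subsets of $G$ is semilinear.
\end{proposition}

\begin{proof}
Multiplication by a compact open set preserves semilinearity. So by \eqref{eq:good} it suffices to show that $Y_\infty=Y\t^\BN K$ is semilinear, where $K$ is good, $Y$ is semilinear and $K$-bi-invariant, and $\t=t^\omega$ with $\omega\in\L^+$. Let $J$ be the set of simple roots killing $\omega$, and put $U_w=\dot wU\dot w\i$.

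(a) Every $g\in G$ can be written as $at^\mu u$ with $\mu\in w\L^+$, $u\in U_w$ and $a,u$ bounded, for some $w\in W$. We call $w$ a \emph{color} of $g$.

Write $g=a_1t^\l b_1$ with $\l\in\L^+$ and $a_1,b_1$ bounded. The open sets $U^-ZU\dot w\i$ cover $G$. Hence $b_1=vzu_1\dot w\i$ for some $w$, with bounded factors. Then $g=a_1(t^\l vt^{-\l})z\dot w\i\cdot t^{w\l}\cdot\dot wu_1\dot w\i$, which proves (a).

(b) There are $m\in\BN$ and finite sets $E\subset G$ and $E'\subset M_J$ with the following property. If $g$ and $g\t^d$ have a common color, then there are $a\in E$, $b\in E'$ and $\mu\in\L$ with $g\t^j\in Kat^{\mu+j\omega}bK$ for $m\le j\le d-m$.

Write $g=at^\mu u$ and $g\t^d=a't^{\mu'}u'$ as in (a), with the same $w$. Put $u_d=\t^{-d}u\t^d$. Then
$$a\i a'=t^{\mu+d\omega-\mu'}\cdot\big(t^{\mu'}u_du'{}\i t^{-\mu'}\big)$$
is a bounded element of $ZU_w$, so the second factor is bounded. As $\mu'\in w\L^+$, it follows that $u_d$ is bounded.

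Write $u=bu_+u_-$ with $b\in U_w\cap M_J$, $u_+\in U_w\cap U_J$ and $u_-\in U_w\cap U_J^-$. Since $u$ and $u_d$ are bounded, so are $b$, $u_+$ and $\t^{-d}u_-\t^d$. Hence for a suitable fixed $m$, both $\t^{-j}u_+\t^j$ and $\t^{-j}u_-\t^j$ lie in $K$ when $m\le j\le d-m$. For these $j$ we get $g\t^j\in at^{\mu+j\omega}bK$. Replacing $a$ and $b$ by representatives modulo $K$ proves (b).

For a $K$-bi-invariant semilinear set $Y'$, put $X_{a,b}=\{\mu\in\L;\ at^\mu b\in Y'\}$ and
$$\Phi(Y')=Y'\cup Y'\t K\cup\bigcup_{a\in E,\,b\in E'}Ka\,t^{X_{a,b}+\BN\omega}\,bK.$$
This set is semilinear by Proposition \ref{prop:bool}. It lies in $Y'\t^\BN K$, because $E'$ commutes with $\t$. By \eqref{eq:good}, all iterates $\Phi^r(Y)$ lie in $Y_\infty$.

Now let $g\in Y$ and $n\in\BN$. Choose a color for each $g\t^j$ with $0\le j\le n$. Starting at $0$, go to the last occurrence of the current color, then to the next index, and repeat. This divides $\{0,\dots,n\}$ into at most $|W|$ intervals, each with end points of the same color. By (b), at most $2m+1$ applications of $\Phi$ carry us across such an interval, and one more takes us to the next. Hence $Y_\infty=\Phi^{|W|(2m+2)}(Y)$.
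\end{proof}

\section{Open subsemigroups}

In this section $\G\subset G$ is a subsemigroup containing a compact open subgroup $K$. Let $B^+$ be the monoid of central $\b\in\L$ with $t^\b\in\G$, and let $B$ be the group it generates.

\begin{proposition}\label{prop:dich}
At least one of the following holds.

(1) All roots in some connected component of $\Pi$ are bounded on $\k(\G)$.

(2) Some conjugate of $\G$ is contained in $\CO_J$ for some $J\ne\Pi$.

(3) The monoid $\G'=\G t^B$ is a group and contains $G^+$.
\end{proposition}

\begin{proof}
All three statements are invariant under conjugation of $\G$. Assume that (1) and (2) fail.

Let $J$ be the set of simple roots that are bounded on $\k(\G)$. By Lemma \ref{lem:perturb}(1), there are $g_n\in\G$ with $\<\a,\k(g_n)\>\to\infty$ for all $\a\in\Pi\setminus J$. By Lemma \ref{lem:perturb}(2), after conjugating $\G$ and $K$, we have
$$t_n:=t^{\l_n}m\in\G,$$
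where $m\in M_J$, and $\l_n$ has type $J$ and is killed by $J$.

(a) $\G$ meets $U^-\dot s_\a P$ for every $\a\in\Pi$.

Since $\G\not\subset\CO_{\Pi\setminus\{\a\}}$, it meets a cell $U^-\dot wP$ with $s_\a\le w$ in the Bruhat order. This cell lies in the closure of $U^-\dot s_\a P$ in $G$, and $\G$ is open. This proves (a).

(b) $J=\emptyset$.

Let $\a\in\Pi\setminus J$ and $\delta\in\G\cap U^-\dot s_\a P$. The element $t_i\delta t_j\in\G$ differs from $t^{\l_i+s_\a\l_j}$ by left and right factors that are bounded independently of $i$ and $j$. For $i$ large compared with $j$, we have $(\l_i+s_\a\l_j)^+=\l_i+ys_\a\l_j$ for some $y$ in the Weyl group of $M_J$. By the definition of $J$, all roots of $M_J$ are therefore bounded on the sequence $s_\a\l_j$. For $\gamma\in J$ we have $\<\gamma,s_\a\l_j\>=-\<\gamma,\a^\vee\>\<\a,\l_j\>$, so $\<\gamma,\a^\vee\>=0$. Thus $J$ is a union of connected components of $\Pi$. As (1) fails, (b) follows.

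(c) $\G P=G$.

The set $\G P$ is left $K$-invariant, hence closed. By (a) it contains $v\dot s_\a$ for some $v\in U^-$. By (b) we have $t_n\in Z$, so $\G P$ contains $t_nvt_n\i\dot s_\a$ and the limit $\dot s_\a$. It then contains $t_n(K\cap U)t_n\i\dot s_\a$ for all $n$. Hence it contains $U\dot s_\a P=P\dot s_\a P$. It follows that $\G P\cdot P\dot s_\a P\subset\G\cdot\G P=\G P$ for every $\a$. Now (c) follows from the Bruhat decomposition.

(d) $G^+\subset\G'$.

Let $w$ be a product of all simple reflections, each taken once. Its fixed vectors in $V$ are central. By (c), $\G$ contains $\dot wu$ for some representative $\dot w$ and some $u\in U$. Since $t_n\i ut_n\to1$, we have $x_n:=\dot wt_n\in\G$ for all $n\ge n_0$, for some $n_0$.

A power of $x_n$ lies in $Z$, and its image under $H$ is fixed by $w$. So a further power lies in $t^\b K$ with $\b\in\L$ central. Then $\b\in B^+$, and $x_n$ is invertible in $\G'$. The group of invertible elements of $\G'$ thus contains $K$ and $x_{n_0}\i x_n=t^{\l_n-\l_{n_0}}$. Conjugating $K$ by these elements and by their inverses, we see that it contains $U$ and $U^-$. This proves (d).

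Finally, let $g\in\G$ and write $g^e=\t k$ as in Lemma \ref{lem:power}, with $\t\in\G$ conjugate to $t^\l$. All conjugates of $t^\l$ lie in $\t G^+\subset\G'$. So $t^\mu\in\G'$ for the central element $\mu=\sum_{w\in W}w\l$, and this forces $\mu\in B$. Hence $t^\l$ is invertible in $\G'$. The same then holds for $\t$ and for $g$.
\end{proof}

\section{Passing from $\bG$ to smaller groups}

\subsection{Automata}
An \emph{automaton} over $G$ consists of a compact open subgroup $K$ and a finite directed graph, with loops and multiple edges allowed. Each edge $\ed$ is labeled by a nonempty compact $K$-bi-invariant set $S_\ed\subset G$. A \emph{run} is a path $\ed_1,\dots,\ed_n$ with $n\ge1$, together with elements $s_i\in S_{\ed_i}$. Its \emph{partial products} are $x_i=s_1\cdots s_i$ for $0\le i\le n$, and its \emph{value} is $x_n$. Let $Y_{\vp\vp'}$ be the set of values of runs from $\vp$ to $\vp'$, with $K$ adjoined if $\vp=\vp'$.

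\begin{theorem}\label{thm:aut}
For every automaton over $G$, the sets $Y_{\vp\vp'}$ are semilinear.
\end{theorem}

We argue by induction on $\dim\bG$. Throughout this section we assume the theorem for all connected reductive groups of smaller dimension. Shrinking $K$ affects only the adjoined set, so we may assume that $K\subset K_0$.

\subsection{Confined runs}
Let $\bL\subsetneq\bG$ be a connected reductive $F$-subgroup, $L=\bL(F)$, and let $\Omega\subset G$ be compact. A run is \emph{$(L,\Omega)$-confined} if there is $h\in G$ such that all of its partial products lie in $hL\Omega$.

\begin{lemma}\label{lem:confined}
There is a semilinear subset of $Y_{\vp\vp'}$ containing the values of all $(L,\Omega)$-confined runs from $\vp$ to $\vp'$.
\end{lemma}

\begin{proof}
Choose a finite nonempty set $\CR$ with $\Omega\subset\CR K$. We define an automaton over $L$ with subgroup $L\cap\bigcap_{r\in\CR}rKr\i$. Its vertices are the pairs $(\vp_1,r)$, with $\vp_1$ a vertex of the given graph and $r\in\CR$. An edge $\ed:\vp_1\to\vp_2$ gives an edge $(\vp_1,r)\to(\vp_2,r')$ with label $L\cap rS_\ed r'{}\i$, whenever this set is nonempty. Denote its sets of values by $Y^L$, and put
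$$Y'=\bigcup_{r,r'\in\CR}Kr\i\,Y^L_{(\vp,r)(\vp',r')}\,r'K\ \subset\ Y_{\vp\vp'}.$$
The sets $Y^L$ are semilinear in $L$ by induction. A maximal split torus of $\bL$ is conjugate into $\bA$, so $Y'$ is semilinear in $G$.

For a confined run, write $x_i=hl_ir_ik_i$ with $l_i\in L$, $r_i\in\CR$ and $k_i\in K$. Then $l_{i-1}\i l_i\in L\cap r_{i-1}S_{\ed_i}r_i\i$. Therefore $x_n=x_0\i x_n=k_0\i r_0\i(l_0\i l_n)r_nk_n$ lies in $Y'$.
\end{proof}

The next lemma says that almost geodesic runs are confined. It is in the spirit of the Morse lemma of \cite{KLP}, but has a short direct proof.

\begin{lemma}\label{lem:morse}
Let $\phi\ne0$ be a rational dominant form and $R>0$. There are $\bL$ and $\Omega$ as above with the following property. For every $g\in G$ with $\phi(\k(g))\ge-R$ there is $h\in G$ such that
$$g=xy,\quad\phi(\k(x))\le R,\quad\phi(\k(y))\le R\qquad\Longrightarrow\qquad x\in hL\Omega.$$
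\end{lemma}

\begin{proof}
Let $J=\{\a\in\Pi;\ \phi(\a^\vee)=0\}$. After scaling, $\phi$ comes from a rational character $\chi$ of the Levi subgroup of type $J$.

Suppose that $J=\Pi$. Then $\phi\circ\k=\log_q|\chi|$ is a homomorphism, so $|\phi(\k(x))|\le2R$. Let $\bL$ be the preimage of the largest subtorus of $\bG/\bG_{\mathrm{der}}$ killed by $\chi$. By \S\ref{sec:notation}(a), we may take $h=1$.

Suppose that $J\ne\Pi$, and take $L=M_J$. Define $f:G\to\BR_{\ge0}$ by $f(vmu)=|\chi(m)|$ on $\CO_J$, and by $f=0$ elsewhere. This function is continuous. Indeed, it is the absolute value of the highest matrix coefficient of the irreducible representation with highest weight $\chi$, in which the highest weight line has stabilizer $P_J$.

Write $g=hzh'$ with $h,h'\in K_0$ and $z\in Z^+$. Write $h\i x=p^-k_1$ and $yh'{}\i=k_2p$, with $p^-\in P^-$, $p\in P$ and $k_1,k_2\in K_0$. Then $k_1k_2=(p^-)\i zp\i$. By \eqref{eq:BT},
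$$\log_qf(k_1k_2)=\phi\big(H(z)-H(p^-)-H(p)\big)\ge-3R.$$
The set $\{k\in K_0;\ f(k)\ge q^{-3R}\}$ is a compact subset of $\CO_J$. So the $U_J^-$-component $v$ of $k_1k_2$ is bounded. Since $(p^-)\i\in vM_J$, we get $x\in hM_Jv\i k_1$.
\end{proof}

\subsection{Finitely many Newton points control the growth}
Let $Q$ be the set of vertices.

\begin{lemma}\label{lem:cycle}
There are finitely many closed runs of length at most $|Q|\,[K_0:K]$, with values $y_j$, with the following property. If $\phi$ is dominant and $\phi(\nu(y_j))\le0$ for all $j$, then $\phi\circ\k$ is bounded above on every $Y_{\vp\vp'}$.
\end{lemma}

\begin{proof}
Let $\CR$ be a set of representatives for $K\backslash K_0$. Consider the following finite weighted graph on $Q\times\CR$. For each $\ed:\vp\to\vp'$ and each $\eta\in H(P\cap r\i S_\ed r')$, there is an edge $(\vp,r)\to(\vp',r')$ of weight $\eta$.

Let $g=s_1\cdots s_n$ be the value of a run, and write $g=kzk'$ with $k,k'\in K_0$ and $z\in Z^+$. Put $\xi_n=k'{}\i$. By descending induction write $s_i\xi_i=\xi_{i-1}p_i$ with $\xi_{i-1}\in K_0$ and $p_i\in P$. Then $kz=\xi_0p_1\cdots p_n$. Since $H$ vanishes on $K_0\cap P$, we get $\k(g)=\sum_iH(p_i)$. If $\xi_i\in Kr_i$, then $p_i\in r_{i-1}\i S_{\ed_i}r_i$. So $\k(g)$ is the weight of a path. It is therefore a sum of weights of simple cycles and a bounded vector.

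For each simple cycle, choose elements of $P$ realizing the weights of its edges, and let $p$ be their product. A conjugate $y_j$ of $p$ is the value of a closed run of the same length as the cycle. The weight of the cycle is $H(p)=H(p^n)/n$, which is $\le\nu(y_j)$ by \eqref{eq:BT}. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:aut}}
Cut a path at its last visit to the initial vertex, and repeat with the remainder. This writes $Y_{\vp\vp'}$ as a finite union of products of labels and sets $Y_{\vo\vo}$. By Proposition \ref{prop:prod}, it suffices to treat the monoid $\G=Y_{\vo\vo}$. We may assume that the graph is strongly connected. We consider the three cases of Proposition \ref{prop:dich}.

\smallskip
\emph{Case (1).} A partial product of a run starting at $\vo$ is carried into $\G$ by one of finitely many right factors. So the roots in the given component of $\Pi$ are bounded on the Hodge points of all these partial products. Let $\bL$ be generated by the radical of $\bG$ and by all $F$-simple factors except the one belonging to this component. By \S\ref{sec:notation}(a), all runs from $\vo$ to $\vo$ are $(L,\Omega)$-confined for a single $\Omega$. So $\G$ is semilinear by Lemma \ref{lem:confined}.

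\smallskip
\emph{Case (2).} After conjugating the automaton, we have $\G\subset\CO_J$. (Lemma \ref{lem:confined} does not require $K\subset K_0$.) Identify $G/M_J$ with the open orbit
$$\{(x\i P_J^-,\,yP_J);\ xy\in\CO_J\}\subset G/P_J^-\times G/P_J.$$
For each vertex $\vp$, the sets $Y_{\vo\vp}\i P_J^-/P_J^-$ and $Y_{\vp\vo}P_J/P_J$ are $K$-stable, hence compact. Their product lies in $G/M_J$, because $Y_{\vo\vp}Y_{\vp\vo}\subset\G$. So all these products lie in $\Omega\i M_J/M_J$ for one compact set $\Omega$.

Given a run from $\vo$ to $\vo$ with value $g$, choose $h$ with $hM_J=(P_J^-,gP_J)$. For a partial product $x$ we have $x\i hM_J=(x\i P_J^-,x\i gP_J)\in\Omega\i M_J/M_J$. Thus $x\in hM_J\Omega$. Again all runs are confined, and $\G$ is semilinear.

\smallskip
\emph{Case (3).} Now $\G'=\G t^B$ is a group containing $G^+$. We record two facts.

(a) For a finite set $E\subset\G'$, there is $\b\in B^+$ with $t^\b E\subset\G$.

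(b) In a family $at^\l b$ with $a,b$ fixed, we may assume that $a\in G^+$.

The first holds because $B=B^+-B^+$. The second holds because $G=G^+Z$ and $Z$ commutes with $t^\L$.

Let $y_j$ be as in Lemma \ref{lem:cycle}. By Lemma \ref{lem:power} and strong connectedness, there are a positive multiple $\l_j\in\L^+$ of $\nu(y_j)$ and elements $a_j,b_j\in G$ such that $a_jt^{n\l_j}b_j\in\G$ for all $n\ge0$. By (b) we may take $a_j\in G^+$. The case $n=0$ then gives $b_j\in\G'$. For $w\in W$, with $\dot w\in G^+$, we have
$$t^{nw\l_j}=(\dot wa_j\i)(a_jt^{n\l_j}b_j)(b_j\i\dot w\i),$$
and the outer factors are fixed elements of $\G'$. Let $X\subset\L$ be the monoid generated by all the $w\l_j$ and by a finite subset of $B^+$ that generates $B$. By (a),
\begin{equation}\label{eq:inside}
t^{\b_0+X}\subset\G\quad\text{for some }\b_0\in B^+.
\end{equation}

The cone $\CC=\BR_{\ge0}X$ is rational, polyhedral and $W$-stable. The dominant forms that are nonpositive on $\CC$ form a cone, generated by finitely many nonzero rational forms $\phi_i$. A vector $v$ lies in $\CC$ if and only if $\phi_i(v^+)\le0$ for all $i$. Indeed, if $\phi$ is nonpositive on $\CC$, then so is its dominant conjugate $\phi^+$, and $\phi(v)\le\phi^+(v^+)$.

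Call $g\in\G$ \emph{$R$-deep} if $\phi_i(\k(g))\le-R$ for all $i$. Given a radius, the ball of that radius about $\k(g)$ lies in $\CC$ for all $R$-deep $g$, provided $R$ is large.

(c) For large $R$, the $R$-deep elements lie in a semilinear subset of $\G$.

If $X$ does not span $V$, there are no $R$-deep elements for large $R$. Otherwise $\BZ X$ has finite index in $\L$. By \eqref{eq:cartan} and (b), each $g\in\G$ lies in some $Kat^\l bK$ with $\l\in\BZ X$ and $\l-\k(g)$ bounded, where $(a,b)$ runs over a fixed finite subset of $G^+\times G$. By \eqref{eq:inside} we have $t^{\BZ X}\subset\G'$, so only pairs with $b\in\G'$ occur. By (a), choose $\b\in B^+$ with $t^\b a,\,t^\b b\in\G$ for all these pairs. Then
$$\bigcup_{(a,b)}Ka\,t^{2\b+\b_0+X}\,bK\ \subset\ \G.$$
Let $x_0\in X$ be as in \S\ref{sec:lattice}(c). If $g$ is $R$-deep and $R$ is large, then $\l-2\b-\b_0-x_0$ lies in $\CC\cap\BZ X$. So $\l\in2\b+\b_0+X$, and $g$ lies in the displayed set. This proves (c).

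Each $\phi_i$ is nonpositive on the $\nu(y_j)$. By Lemma \ref{lem:cycle}, we can enlarge $R$ so that $\phi_i\circ\k\le R$ on all $Y_{\vp\vp'}$. If $g\in\G$ is not $R$-deep, then $\phi_i(\k(g))>-R$ for some $i$. By Lemma \ref{lem:morse}, every run from $\vo$ to $\vo$ with value $g$ is $(L_i,\Omega_i)$-confined, where $L_i$ and $\Omega_i$ depend only on $\phi_i$ and $R$. So $\G$ is the union of $K$, the set in (c), and finitely many semilinear sets given by Lemma \ref{lem:confined}. \qed

\subsection{Proof of Theorem \ref{kleene}}
Boolean operations and products were treated in Propositions \ref{prop:bool} and \ref{prop:prod}. Let $Y=\bigcup_iC_it^{X_i}D_i$, where the $X_i$ are finitely generated submonoids of $\L^+$ and the $C_i,D_i$ are nonempty. Choose a good subgroup $K$ under which all $C_i$ and $D_i$ are bi-invariant.

Take vertices $\vo$ and $\vp_i$, an edge $\vo\to\vp_i$ labeled $C_i$, and an edge $\vp_i\to\vo$ labeled $D_i$. For each generator $\omega$ of $X_i$, add a loop at $\vp_i$ labeled $Kt^\omega K$. By \eqref{eq:good}, the semigroup generated by $Y$ is $Y\cdot Y_{\vo\vo}$. It is semilinear by Theorem \ref{thm:aut} and Proposition \ref{prop:prod}.

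For the last assertion, note that a compact generating set of an open subsemigroup can be enlarged to a compact open one. \qed

\section{Newton points and growth}

\subsection{The Newton points of a semilinear set}
Statements (b) and (c) in the following proof are a variant of the Newton decomposition in \cite{He18}.

\begin{proposition}\label{prop:newton}
There is $e\ge1$ with $\nu(G)\subset\frac1e\L$. If $Y\subset G$ is semilinear, then $\nu(Y)$ is a semilinear subset of $\frac1e\L$.
\end{proposition}

\begin{proof}
We use the extended building of $G$. Identify the apartment of $\bA$ with $V$, so that $K_0$ fixes $0$ and $z\in Z$ acts as translation by $H(z)$. Let $\mathfrak a\subset V$ be a closed alcove and $I$ its pointwise stabilizer. Then $G=INI$ and $\ker H\subset I$. Let $Y^G$ be the union of the conjugates of $Y$.

(a) $IY^GI$ is semilinear.

By \eqref{eq:cartan}, it suffices to show that $Y'=\bigcup_{\mu\in\L}Kt^\mu Yt^{-\mu}K$ is semilinear, for every semilinear $Y$ and every compact open $K$ with $KYK=Y$. Let $A_0$ be the maximal compact subgroup of $\bA(F)$. The set $E=\bigcup_\mu Kt^\mu K\times t^\mu A_0$ is semilinear in $G\times\bA(F)$, and
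$$Y'\times A_0=\big(E\cdot(Y\times A_0)\cdot E\big)\cap(G\times A_0).$$
So (a) follows from Propositions \ref{prop:bool} and \ref{prop:prod} for $\bG\times\bA$.

Let $N_*$ be the set of $x\in N$ for which there is $y\in\mathfrak a$ with the following two properties: the vector $\eta=y-x\i y$ is fixed by the linear part $w$ of $x$, and $y+\epsilon\eta\in\mathfrak a$ for small $\epsilon>0$. In this case $\eta$ is the average $\eta_x$ of $x(0)$ under the powers of $w$.

(b) If $x\in N_*$, then $\nu$ is constant on $IxI$, with value $\eta_x^+$.

It suffices to consider $g=kx$ with $k\in I$. If $\eta=0$, then $g$ fixes $y$. Otherwise $g$ maps $y-\eta+\epsilon\eta$ to $y+\epsilon\eta$ for small $\epsilon\ge0$. So the segments $g^n[y-\eta,y]$ form a local geodesic, and hence a geodesic line. The element $g$ translates this line by a vector of type $\eta^+$. This proves (b).

(c) Every $g\in G$ is conjugate to an element of $IN_*$.

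The isometry $g$ has a fixed point or an axis \cite{Bri}. After conjugation, $\mathfrak a$ contains a fixed point $y$, or it contains a segment of an axis with an interior point $y$. Conjugating by an element of $I$, we may assume that $g=kx$ with $k\in I$ and $x\in N$. Then $g\i$ and $x\i$ agree on $\mathfrak a$. In the first case $\eta=0$. In the second case the axis contains $[y-\eta,y+\epsilon\eta]$, and $x\i(y+\epsilon\eta)=y-\eta+\epsilon\eta$. So the linear part of $x$ fixes $\eta$. This proves (c).

By (b) and (c), we have $\nu(Y)=\{\eta_x^+;\ x\in N_*\cap IY^GI\}$. Modulo $\ker H$, the group $N$ is a finite union of cosets $t^\L x_0$. Fix $x_0$ and the facet of $\mathfrak a$ containing $y$. The conditions for $t^\l x_0\in N_*$ are then rational linear equations and inequalities in $(\l,y)$. Eliminating $y$, we see that $\{\l;\ t^\l x_0\in N_*\}$ is semilinear. So is $\{\l;\ t^\l x_0\in IY^GI\}$, by (a). Finally, $\l\mapsto\eta_{t^\l x_0}^+$ is given by finitely many rational affine maps on rational polyhedra. The proposition follows.
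\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $O_F^\times$ be the group of units of $F$. In $G\times F^\times$, the compact open set $\tilde S=S\times\varpi\i O_F^\times$ generates the semigroup $\bigcup_{n\ge1}S^n\times\varpi^{-n}O_F^\times$. By Theorem \ref{kleene} for $\bG\times\mathbb G_m$, this semigroup is semilinear. So (1) follows from Proposition \ref{prop:bool}, and (2) from Proposition \ref{prop:newton}.

We turn to (3). Let $G_1,G_2,\dots$ be the terms of the union \eqref{eq:cartan}, and put
$$X_i=\big\{(\l,n)\in\L^+\times\BZ_{\ge1};\ k_it^\l z_ik_i'\in S^n\setminus(G_1\cup\dots\cup G_{i-1})\big\}.$$
These sets are semilinear by (1) and Proposition \ref{prop:bool}. The element $k_it^\l z_ik_i'$ has Hodge point $\l+H(z_i)$. Hence the $K$-double cosets in $S^n$ correspond bijectively to the pairs $(i,\l)$ with $(\l,n)\in X_i$.

By \S\ref{sec:lattice}(b), divide the $X_i$ into finitely many disjoint pieces $(\l_0,n_0)+\sum_{j\ge1}\BN(\l_j,n_j)$ with linearly independent periods $(\l_j,n_j)$. All $n_j$ are positive, since each $S^n$ is compact. A piece contributes $T^{n_0}/\prod_j(1-T^{n_j})$ to the series counting double cosets. So the count is eventually quasi-polynomial. To compute volumes we may take $K$ good. By \eqref{eq:good}, the piece then contributes
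$$\frac{\vol(Kt^{\l_0}z_iK)\,T^{n_0}}{\prod_j\big(1-q^{\<2\rho,\l_j\>}T^{n_j}\big)}$$
to $\sum_n\vol(S^n)T^n$. This proves (3).

For (4), let $\Delta$ be the convex hull of the points $\l_j/n_j$, taken over the periods of all pieces. Then $\k(S^n)$ lies in a bounded neighborhood of $n\Delta$.

Conversely, a point of $n\Delta$ has the form $\sum c_j\l_j$ with $c_j\ge0$ and $\sum c_jn_j=n$. In each piece, take an element of $G$ corresponding to the coefficients $\lfloor c_j\rfloor$. Multiply these finitely many elements together, inserting elements of $K$ as in Lemma \ref{lem:perturb}(1). We obtain $g\in S^{n'}$ with $n'-n$ and $\k(g)-\sum c_j\l_j$ bounded. Adding or deleting boundedly many final factors from $S$, we may assume that $n'=n$. So $\k(S^n)$ is at bounded Hausdorff distance from $n\Delta$.

For $g\in S^n$ we get $\nu(g)=\lim_j\k(g^j)/j\in n\Delta$. Moreover, every double coset $KgK$ contains an element whose Newton point is at bounded distance from $\k(g)$; otherwise some sequence $g_n$ would contradict Lemma \ref{lem:perturb}(2). So $\nu(S^n)$ is also at bounded Hausdorff distance from $n\Delta$.

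Apply Lemma \ref{lem:cycle} to the automaton over $G\times F^\times$ with subgroup $K\times O_F^\times$ and a single loop labeled $\tilde S$. It gives elements $y_j\in S^{m_j}$ with $m_j\le[K_0:K]$. Put $c'=\max_j\<2\rho,\nu(y_j)\>/m_j$. The form $(v,n)\mapsto\<2\rho,v\>-c'n$ is dominant, so $2\rho\le c'n+O(1)$ on $\k(S^n)$. Hence $c\le c'$. Since $\nu(S^m)\subset m\Delta$ for all $m$, the formula for $c$ follows.

It remains to estimate the volume. By \eqref{eq:cartan} and \eqref{eq:good},
$$\vol(S^n)\asymp\sum_{v\in\k(S^n)}q^{\<2\rho,v\>}.$$
Let $\Delta_0$ be the face of $\Delta$ where $2\rho=c$. A suitable bounded neighborhood of $n\Delta_0$ contains at least a constant times $n^d$ points of $\k(S^n)$. This gives the lower bound. Since $\Delta$ is a polytope, a point $v\in\k(S^n)$ with $\<2\rho,v\>\ge cn-j$, where $j\in\BN$, lies within distance $O(j+1)$ of $n\Delta_0$. There are $O(n^d(j+1)^{\dim V})$ such points in the lattice $H(Z)$. Summing over $j$ with weights $q^{cn-j}$ gives the upper bound. \qed

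\end{document}
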